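\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,fullpage,hyperref}
\setlist[enumerate]{leftmargin=*,label=(\arabic*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\epsilon}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\step}[1]{\vskip.5em\noindent{\bf #1.}}

\begin{document}

\title{The blow-up rate for wave maps into the sphere without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

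\begin{abstract}
We study smooth wave maps from $\R^{1+2}$ into $\Sp^2$ whose energy is slightly above that of the ground state, with no symmetry assumption. We prove that if such a solution blows up at time $T$, then the running supremum of $(T-t)\|(u,\rd_tu)\|_{\dot H^2\times\dot H^1}$ is at least $\exp((1-o(1))\sqrt{|\log(T-t)|})$. This is the rate of the corotational solutions of Rapha\"el and Rodnianski, so the constant in the exponent is optimal. The proof rests on a decay estimate for the excess energy in the backward light cone. The same estimate shows that slowly concentrating bubbles have no neck.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article has two aims:
\begin{itemize}
\item {\it To find the slowest possible blow-up rate for wave maps near the ground state.} Without symmetry, singularities are known to form faster than the self-similar rate, but not by how much. We prove a lower bound that matches the stable corotational rate (Theorem~\ref{t:rate}).
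\item {\it To prove a local energy decay estimate around a concentrating bubble.} We measure how quickly the energy that does not belong to the bubble has to leave the light cone (Theorem~\ref{t:decay}), and deduce a no-neck property (Corollary~\ref{c:neck}).
\end{itemize}
We first describe the equation and its ground states. The results are stated in Section~\ref{s:results}, which also explains the main ideas.

\subsection{The wave map equation}
A map $u:\R^{1+2}\to\Sp^2\subset\R^3$ is a \emph{wave map} if
\begin{equation}\label{wm}
\Box u=-(|\nb u|^2-|u_t|^2)u,\qquad \Box=-\rd_t^2+\Delta .
\end{equation}
Here $\nb$ is the spatial gradient, and we write $\rd=(\rd_t,\nb)$. Data and solutions are called \emph{classical} if they are smooth and, at each time, constant with zero velocity outside a compact set. The energy, momentum and charge densities are
\[
e=\tfrac12|\rd u|^2,\qquad p_j=-u_t\cdot\rd_ju,\qquad q=u\cdot(\rd_1u\times\rd_2u).
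\]
Their integrals are conserved, and $\int q\,dx$ is $4\pi$ times the degree.

\subsection{Ground states}
The Belavin--Polyakov decomposition \cite{BP} of the energy is
\begin{equation}\label{bp}
e=q+\tfrac12|u_t|^2+\tfrac12|\psi|^2,\qquad \psi=\psi[u]:=\rd_1u+u\times\rd_2u .
\end{equation}
Hence a map of degree one has energy at least $4\pi$. Equality holds for the \emph{ground states}
\begin{equation}\label{gs}
Q(x)=R\,Q_0\Big(\frac{x-\xi}{\lambda}\Big),\qquad Q_0(x)=\frac{(2x_1,2x_2,1-|x|^2)}{1+|x|^2},\qquad
|\nb Q|^2=\frac{8\lambda^2}{(\lambda^2+|x-\xi|^2)^2},
\end{equation}
where $R\in SO(3)$, $\xi\in\R^2$ and $\lambda>0$.

\subsection{Scaling and blow-up rates}
The equation and the energy are invariant under $u(t,x)\mapsto u(\mu t,\mu x)$. For a solution with lifespan $[0,T)$, the scale invariant measures of concentration are $(T-t)\|\nb\rd u(t)\|_{L^2}$ and $(T-t)\|\rd u(t)\|_{L^\infty}$. They would stay bounded for a self-similar singularity. Our question is how fast they must grow.

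\section{The main results}\label{s:results}

\subsection{Review of singularity formation}
The general description of singularities is due to Sterbenz and Tataru. In the equivariant case it goes back to Struwe \cite{Str}.

\begin{theorem}[\cite{ST1,ST2}]\label{t:ST}
Suppose that a classical wave map blows up at time $T<\infty$. Then there are $x_0\in\R^2$, points $(t_n,x_n)\to(T,x_0)$ with $\limsup|x_n-x_0|/(T-t_n)<1$, and scales $r_n=o(T-t_n)$, such that $u(t_n+r_nt,x_n+r_nx)$ converges strongly in $H^1_{loc}$ to a Lorentz transform of a nonconstant harmonic map of finite energy.
\end{theorem}

Such harmonic maps have energy $4\pi|d|$, where $d$ is the degree. So $4\pi$ is the threshold for blow-up. Slightly above it, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} showed that a singular solution splits into a regular part and one moving ground state, with scale $\lambda(t)=o(T-t)$. Neither result quantifies the ratio $\lambda(t)/(T-t)$.

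On the constructive side, Rapha\"el and Rodnianski \cite{RR} found corotational solutions, with energy arbitrarily close to $4\pi$, for which
\begin{equation}\label{RR}
\lambda(t)=(T-t)\,e^{-\sqrt{|\log(T-t)|}+O(1)} .
\end{equation}

\subsection{The blow-up rate}
Our main theorem says that, to leading order in the exponent, nothing near the ground state blows up more slowly than \eqref{RR}.

\begin{theorem}[Rate Theorem]\label{t:rate}
There are $\eps_0,c>0$ with the followin property. Let $u$ be a classical wave map with energy less than $4\pi+\eps_0$ that blows up at time $T<\infty$. Then, as $t\to T$,
\begin{align}
\sup_{0\le t'\le t}(T-t')\|\nb\rd u(t')\|_{L^2}&\ge\exp\Big((1-o(1))\sqrt{|\log(T-t)|}\Big),\label{rate-H2}\\
\sup_{0\le t'\le t}(T-t')\|\rd u(t')\|_{L^\infty}&\ge\exp\Big(c\sqrt{|\log(T-t)|}\Big).\label{rate-Lip}
\end{align}
\end{theorem}

\begin{remark}[Optimality and scope]For the solutions \eqref{RR}, the remainder is controlled in \cite{RR} together with its second derivatives, and $\|\nb\rd u(t)\|_{L^2}\approx\lambda(t)^{-1}$. Thus the constant $1$ in \eqref{rate-H2} cannot be increased.

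Some restriction on the energy is necessary. The $2$-equivariant solutions of \cite{RR} have energy close to $8\pi$ and $\lambda(t)\approx(T-t)|\log(T-t)|^{-1/2}$. We do not treat energies between $4\pi+\eps_0$ and $8\pi$. Note also that \eqref{rate-H2} and \eqref{rate-Lip} concern the running supremum, and do not exclude oscillation of the norms themselves.
\end{remark}

\subsection{Decay of the excess energy}
The analysis is local. We put the singular point at the origin and reverse time, so that $u$ is smooth in the cone
\[
C=\{(t,x):0<t\le1,\ |x|\le t\}.
\]
Let $\cE(t)$, $\cP(t)$ and $\cN(t)$ be the integrals of $e$, $p$ and $q$ over $B_t=\{|x|\le t\}$ at time $t$. They have limits as $t\to0$; see Section~\ref{s:cons}. The \emph{excess energy} is
\[
\eps(t)=\cE(t)-4\pi .
\]

\begin{definition}
A smooth wave map in $C$ is \emph{normalized} if $\cP(0+)=0$, $\cN(0+)=4\pi$ and $\eps(t)\le\eps_0$ for all $t$. We use the same term in rescaled cones.
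\end{definition}

The solutions in Theorem~\ref{t:rate} can be normalized by the symmetries of the equation (Lemma~\ref{l:normalize}). At each time, a normalized solution is close to a ground state $Q_t$, whose scale we call $\lambda(t)$ (Lemma~\ref{l:mod}). To measure concentration in a way that survives Lorentz transformations, we set
\[
m_1(t)^2=t\int_{t/2}^t\int_{B_{t'}}|\rd u|^4\,dx\,dt',\qquad
m_2(t)^2=m_1(t)^2+t\int_{t/2}^t\int_{B_{t'}}|\rd^2u|^2\,dx\,dt',
\]
and $M_i(t)=\sup_{t\le t'\le1}m_i(t')$.

\begin{theorem}[Decay Theorem]\label{t:decay}
Let $\eps_0$ be sufficiently small, and let $u$ be normalized.
\begin{enumerate}
\item There is a universal $c>0$ such that
\[
\eps(t)\lesssim\exp\Big(-c\,\frac{|\log t|}{\log M_1(t)}\Big),\qquad 0<t\le1 .
\]
\item If $t_n\to0$ and $\log M_2(t_n)=O(\sqrt{|\log t_n|})$, then
\[
\frac{\lambda(t_n)^2}{t_n^2}\lesssim\eps(t_n)\le\exp\Big(-(2-o(1))\sqrt{|\log t_n|}\Big).
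\]
\end{enumerate}
\end{theorem}

Closeness in energy does not imply uniform closeness, because a neck of finite length can have arbitrarily small energy. The decay estimate rules out necks unless concentration is faster than self-similar by a fixed power.

\begin{corollary}[No neck]\label{c:neck}
There is $\nu>0$ such that, if $u$ is normalized and $\|\rd u(t)\|_{L^\infty(B_t)}=O(t^{-1-\nu})$, then $\|u(t)-Q_t\|_{L^\infty(B_t)}\to0$ and $Q_t(\infty)$ converges as $t\to0$.
\end{corollary}

\begin{remark}[Earlier work]
Blow-up for \eqref{wm} was observed numerically in \cite{BCT}. It was first constructed by Rodnianski--Sterbenz \cite{RS} and Krieger--Schlag--Tataru \cite{KST}. The law \eqref{RR} was refined formally by Ovchinnikov--Sigal \cite{OS} and rigorously by Kim \cite{Kim}. Still under symmetry, Jendrej--Lawrie--Rodriguez \cite{JLR} related the rate to a prescribed radiation field. Without symmetry, Grinis \cite{Gr} proved quantization of the energy in the interior of the cone, and Krieger--Miao--Schlag \cite{KMS} studied perturbations of the solutions of \cite{KST}. We are not aware of an earlier quantitative lower bound, beyond the self-similar one, that applies to arbitrary solutions near the ground state. Theorem~\ref{t:rate} is similar in spirit to the theorem of Merle--Rapha\"el \cite{MR} for the mass critical Schr\"odinger equation, where the stable rate also appears as a one-sided bound near the soliton.
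\end{remark}

\subsection{Remarks on the proof}
Put $b=\lambda/t$. We prove two facts about stretches of scales on which $\eps(t)$ varies slowly.

\begin{enumerate}
\item {\it The excess is the kinetic energy of the tail of the bubble.} For most times,
\[
\eps(t)=(2\pi+o(1))\,b(t)^2\log\frac1{\eps(t)} .
\]
This is Proposition~\ref{p:structure}. The topological charge allows us to subtract the energy of the bubble from the scaling monotonicity formula, so that $u$ is self-similar up to an error small \emph{relative to $\eps$}. We then remove the other possible contributions to the excess in three regions: the bulk of the cone, a layer along its boundary, and the neck around the bubble. The bounds on $m_1$ and $m_2$ are needed only in the boundary layer.

\item {\it The tail must radiate.} From far away the bubble is a dipole of strength comparable to $\lambda(t)$. Pairing with an explicit free wave shows that the flux through the cone is at least $4\pi\int b^2\,dt/t$, to leading order. This is Proposition~\ref{p:rad}.
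\end{enumerate}

In the variables $s=|\log t|$ and $y=\log(1/\eps)$, the two facts combine to an integrated form of $yy'\ge2$. This gives $y\ge(2-o(1))\sqrt s$. That the flux through the cone determines \eqref{RR} is a principal point of \cite{RR}, where it enters a modulation equation for specially prepared data. Here no modulation equation is derived.

Section~\ref{s:prelim} collects the results that we quote, and Section~\ref{s:cone} contains the basic estimates in the cone. The two facts are proved in Sections~\ref{s:structure} and~\ref{s:rad}, and the main results in Section~\ref{s:proofs}.

\section{Notation and preliminaries}\label{s:prelim}

\subsection{Notation}
We use polar coordinates $(r,\theta)$ and the vector fields $L=\rd_t+\rd_r$ and $S=t\rd_t+x\cdot\nb$. Greek indices are raised with $\mathbf m=\mathrm{diag}(-1,1,1)$. The stress-energy tensor
\[
T_{\alpha\beta}=\rd_\alpha u\cdot\rd_\beta u-\tfrac12\mathbf m_{\alpha\beta}\,\rd^\gamma u\cdot\rd_\gamma u
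\]
is divergence free, and it is nonnegative on pairs of future causal vectors. On vector fields along $u$, we write $D_\alpha$ for the covariant derivative and $J=u\times$ for the complex structure. Littlewood--Paley projections are denoted by $P_k$. In arguments with sequences we pass to subsequences freely and often drop the index.

By \eqref{wm} and \eqref{bp},
\begin{equation}\label{dirac}
D_tu_t=(D_1-JD_2)\psi,\qquad D_t\psi=(D_1+JD_2)u_t .
\end{equation}
Therefore
\begin{equation}\label{excess-current}
\rd_t\tfrac12(|u_t|^2+|\psi|^2)=\rd_1(u_t\cdot\psi)+\rd_2(Ju_t\cdot\psi).
\end{equation}
The current on the right has length $|u_t||\psi|$. So $|u_t|^2+|\psi|^2$ obeys the same local inequality in light cones as the energy density. Finally, the conservation law $\rd^\alpha(u\times\rd_\alpha u)=0$ can be written as
\begin{equation}\label{noether}
\rd_t(u\times u_t)=\rd_1(u\times\psi)+\rd_2\psi .
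\end{equation}

\subsection{Small wave maps}
We use three results about small solutions. The bound in the first is one of the Strichartz components of the $S$ norm of \cite{ST1}.

\begin{theorem}[\cite{Tao,Tat2,ST1}]\label{t:small}
Classical data of sufficiently small energy generate a global classical solution, and $\|P_k\rd u\|_{L^8_tL^\infty_x}\lesssim2^{7k/8}$ for all $k$.
\end{theorem}

\begin{theorem}[\cite{Tat1}]\label{t:besov}
Let $(u_0,u_1)$ be classical data for which $\mu=\|u_0-u_0(\infty)\|_{\dot B^1_{2,1}}+\|u_1\|_{\dot B^0_{2,1}}$ is sufficiently small. If $w$ is the free wave with the same data, then $\|\rd(u-w)\|_{L^\infty L^2}\lesssim\mu^2$.
\end{theorem}

Indeed, the solution is obtained in \cite{Tat1} by a contraction argument, and this is the estimate for the nonlinear Duhamel term. The third result is the channel of energy inequality.

\begin{theorem}[\cite{DJKM}]\label{t:channel}
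There is $\delta>0$ with the following property. Let $u$ be a classical wave map of sufficiently small energy such that, at time $t=1$,
\[
\|\rd u\|_{L^2(|r-1|>\delta)}+\|Lu\|_{L^2}+\|r^{-1}\rd_\theta u\|_{L^2}\le\delta\|\rd u\|_{L^2}.
\]
Then, for each $t\ge1$, at least half of the energy lies in $\{r>t-\frac12\}$.
\end{theorem}

We localize these results by the usual \emph{truncation}. Suppose that smooth data have small energy $\eta$ on an annulus $\{R<r<2R\}$. Then some circle is mapped to a curve of length $O(\sqrt\eta)$. Interpolating in a chart, we can make the data constant on one side of the annulus and leave them unchanged on the other. The new data are smooth and have energy $O(\eta)$ on the annulus.

Truncation, finite speed of propagation and Theorem~\ref{t:small} give a constant $e_1>0$ with two properties. First, a classical solution can be continued as long as its energy in discs of some fixed radius stays below $e_1$. Second, if a smooth wave map on a cylinder $I\times B$ has energy at most $e_1$ on each time slice, then
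\begin{equation}\label{holder}
\|u\|_{L^1(I';C^{1/9}(B'))}\le C_{I',B',I,B}\qquad\text{for }I'\Subset I,\ B'\Subset B .
\end{equation}

\subsection{Two static estimates}

\begin{theorem}[Rigidity \cite{BMS}]\label{t:rigid}
If $v\in\dot H^1(\R^2;\Sp^2)$ has degree one, then there is a ground state $Q$ with $\|\nb(v-Q)\|_{L^2}^2\lesssim\|\nb v\|_{L^2}^2-8\pi$.
\end{theorem}

\begin{theorem}[Energy convexity {\cite[Theorem~3.1]{CM}}]\label{t:CM}
Let $v,h\in H^1(B;\Sp^2)$ agree on the boundary of a disc $B$. If $h$ is harmonic with sufficiently small energy, then $\frac12\int_B|\nb(v-h)|^2\le\int_B(|\nb v|^2-|\nb h|^2)$.
\end{theorem}

Let $v$ have small energy on $B$, and let $h$ minimize the energy with the same boundary values. We call $h$ the \emph{harmonic replacement} of $v$. Gluing $v$ to $h$ gives a map of $\Sp^2$ with small energy, hence of degree zero. So $\int_Bq[v]=\int_Bq[h]$. By \eqref{bp} and Theorem~\ref{t:CM},
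\begin{equation}\label{replace}
\tfrac12\|\nb(v-h)\|_{L^2(B)}^2+\|\psi[h]\|_{L^2(B)}^2\le\|\psi[v]\|_{L^2(B)}^2 .
\end{equation}

\subsection{A compactness lemma}
The following is a linearized version of the compactness argument in \cite{ST2}.

\begin{lemma}\label{l:compact}
Let $u_n$ be smooth wave maps on $I\times B$, with energy at most $e_1$ on each time slice. Let $h_n:B\to\Sp^2$ be harmonic with $\|\nb h_n\|_{L^\infty}\lesssim1$, and let $\delta_n\to0$. Assume that $z_n=(u_n-h_n)/\delta_n$ and $\rd z_n$ are bounded in $L^\infty L^2$. If $Yz_n$ is precompact in $L^2$ for some smooth timelike vector field $Y$, then $\rd z_n$ is precompact in $L^2_{loc}$.
\end{lemma}

\begin{proof}
We may assume that $z_n\to z$ weakly in $H^1$ and strongly in $L^2$. Subtracting the two equations gives $\Box z_n=f_n+g_n$, where $f_n$ is bounded in $L^2$ and $|g_n|\le\delta_n|\rd z_n|^2$. Thus $f_n\rightharpoonup\Box z$.

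Interpolating \eqref{holder} with the convergence $u_n-h_n\to0$ in $L^2$, we find that $u_n-h_n\to0$ locally in $L^1L^\infty$. Since $|z_n||g_n|\le|u_n-h_n||\rd z_n|^2$, it follows that $z_n\cdot g_n\to0$ in $L^1_{loc}$. Hence, in distributions,
\[
\rd^\alpha z_n\cdot\rd_\alpha z_n=\tfrac12\Box|z_n|^2-z_n\cdot\Box z_n\longrightarrow\rd^\alpha z\cdot\rd_\alpha z .
\]
On compact sets, the form $\rd^\alpha z\cdot\rd_\alpha z+K|Yz|^2$ is positive definite for large $K$. It passes to the limit, so the convergence is strong.
\end{proof}

\section{Wave maps in the light cone}\label{s:cone}

\subsection{Conservation laws}\label{s:cons}
Let $u$ be a smooth wave map in $C$, and let $g(x)=u(|x|,x)$ be its trace on the lateral boundary. The energy flux is
\begin{equation}\label{flux}
\cF(t_1,t_2):=\cE(t_2)-\cE(t_1)=\frac12\int_{t_1<r<t_2}|\nb g|^2,\qquad|\nb g|^2=|Lu|^2+|r^{-1}\rd_\theta u|^2 .
\end{equation}
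By Stokes' theorem, $\cN(t_2)-\cN(t_1)=\int_{t_1<r<t_2}q[g]$. Also $|T(L,\omega\cdot\nb)|\le T(L,\rd_t)$ for unit vectors $\omega$. So $|\cN'|\le\cE'$ and $|\cP'|\le\cE'$, and all three quantities have limits at $t=0$.

We extend $u(t)$ from $B_t$ to the plane by setting
\[
\tilde u_t(x)=g(t^2x/|x|^2)\qquad\text{for }|x|>t .
\]
This map has Dirichlet energy at most $\cE(t)+\cF(0,t)$. The inversion reverses orientation, so $\int q[\tilde u_t]=\cN(0+)$. In particular $\cN(0+)\in4\pi\mathbb Z$; see \cite{BC}.

From now on $u$ is normalized. Then $\cE(0+)\ge4\pi$, and consequently
\begin{equation}\label{basic}
\cF(0,t)+|\cP(t)|+|\cN(t)-4\pi|+\int_{B_t}(|u_t|^2+|\psi|^2)\lesssim\eps(t).
\end{equation}
Moreover,
\begin{gather*}
\frac d{dt}\int_{B_t}xe=\cP+O(t\cE'),\qquad
\frac d{dt}\int_{B_t}x\cdot p=\int_{B_t}|u_t|^2+O(t\cE'),\\
\frac d{dt}\int_{B_t}r^2e=2\int_{B_t}x\cdot p+t^2\cE' .
\end{gather*}
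We integrate these identities from $t=0$. Since $\eps(t)$ is nondecreasing, we obtain
\begin{equation}\label{moments}
\Big|\int_{B_t}xe\Big|\lesssim t\,\eps(t),\qquad\int_{B_t}r^2e\lesssim t^2\eps(t).
\end{equation}

\subsection{The bubble}

\begin{lemma}\label{l:mod}
For each $t$ there is a ground state $Q_t$, with parameters $R(t),\xi(t),\lambda(t)$, such that $z=u(t)-Q_t$ and $b=\lambda/t$ satisfy
\begin{gather}
\int_{B_t}\Big(|\nb z|^2+|z|^2|\nb Q_t|^2+\frac{r^2}{t^2}|\nb Q_t|^2\Big)\lesssim\eps(t),\label{mod1}\\
b^2\lesssim\frac{\eps(t)}{\log(1/\eps(t))},\qquad|\xi|\lesssim t\,\eps(t).\label{mod2}
\end{gather}
In addition,
\begin{equation}\label{m-eps}
m_1(t)^2\gtrsim\eps(t)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\eps=\eps(t)$. Theorem~\ref{t:rigid} gives $Q=Q_t$ with $\|\nb(\tilde u_t-Q)\|_{L^2}^2\lesssim\eps$. We choose it measurably in $t$.

Let $\bar z$ be the mean of $\tilde u_t-Q$ for the measure $|\nb Q|^2dx$. The Poincar\'e inequality on $\Sp^2$ gives $\int|\tilde u_t-Q-\bar z|^2|\nb Q|^2\lesssim\eps$. Since $|\tilde u_t|=1$, it follows that $|\bar z|^2\lesssim\int_{\Sp^2}(|\omega+\bar z|-1)^2d\omega\lesssim\eps$. This bounds the second term in \eqref{mod1}.

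By \eqref{basic} and \eqref{moments}, $\int_{\R^2}\min(r,t)^2|\nb Q|^2\lesssim t^2\eps$. This bounds the third term. In view of \eqref{gs}, it also gives $|\xi|+\lambda\ll t$ and $b^2\log(1/b)\lesssim\eps$, which implies the first bound in \eqref{mod2}. Expanding $e$ around $Q$ and using \eqref{mod1}, we get $\int_{B_t}xe=4\pi\xi+O(t\eps)$. So the bound for $\xi$ follows from \eqref{moments}.

Finally, H\"older's inequality on the disc $\{|x-\xi|<\lambda\}$ gives $\int_{B_t}|\nb u|^4\gtrsim\lambda^{-2}\gtrsim(t^2\eps)^{-1}$. This proves \eqref{m-eps}.
\end{proof}

The local length scale of the solution is $\rho(t,x)=\lambda(t)+|x-\xi(t)|$. It varies slowly in time.

\begin{lemma}\label{l:slow}
Let $\lambda(t)\le\rho_0\le t/4$ and $|t'-t|\le\rho_0$. Then
\[
|\lambda(t')-\lambda(t)|+|\xi(t')-\xi(t)|=o(\rho_0)\qquad\text{as }\eps:=\eps(\max(t,t'))\to0,
\]
uniformly over normalized solutions.
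\end{lemma}

\begin{proof}
Suppose that $|\varphi|+\rho_0|\nb\varphi|\le1$. Then $|\frac d{dt}\int_{B_t}\varphi e|\lesssim\sqrt\eps/\rho_0+\cE'$. On the other hand, $e\mathbf 1_{B_t}$ and $\frac12|\nb Q_t|^2$ are $O(\sqrt\eps)$ apart in $L^1$. So the energy measures of $Q_t$ and $Q_{t'}$, centered at $\xi(t)$ and rescaled by $\rho_0$, are $O(\sqrt\eps)$ apart in the bounded Lipschitz distance. By \eqref{gs}, the parameters $(\xi,\lambda)\in\R^2\times[0,\infty)$ depend continuously on this measure, where $\lambda=0$ corresponds to a point mass. The rescaled parameters of $Q_t$ lie in a compact set, and the claim follows.
\end{proof}

\subsection{The monotonicity formula}
We use the scaling multiplier of \cite{ST2}. The new point is that the right-hand side below involves only the excess.

\begin{lemma}\label{l:mono}
For $N\ge2$,
\[
\int_{t_1}^{Nt_1}\int_{B_t}\frac{|Su|^2}{t^3}\,dx\,dt\lesssim\eps(Nt_1)+\sqrt N\,\cF(t_1,Nt_1).
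\]
\end{lemma}

\begin{proof}
Let $\varrho=((t+t_1)^2-r^2)^{1/2}$, and let $X=\varrho^{-1}(S+t_1\rd_t)$, a unit timelike vector field. We have $\rd_\alpha X_\beta=\varrho^{-1}(\mathbf m_{\alpha\beta}+X_\alpha X_\beta)$, so that $T^{\alpha\beta}\rd_\alpha X_\beta=\varrho^{-1}|Xu|^2$. On the lateral boundary, $T(L,X)\le2X^0T(L,\rd_t)$ and $X^0\lesssim\sqrt N$. Thus $\cE_X(t)=\int_{B_t}T(\rd_t,X)$ satisfies
\[
\int_{t_1}^{Nt_1}\int_{B_t}\frac{|Xu|^2}{\varrho}\le\cE_X(t_1)-\cE_X(Nt_1)+C\sqrt N\,\cF(t_1,Nt_1).
\]
At time $t_1$ we have $X^0=1+O(r^2/t_1^2)$ and $X^j=O(r/t_1)$. So $\cE_X(t_1)\le4\pi+C\eps(t_1)$, by \eqref{basic} and \eqref{moments}.

For a lower bound, rotate at a given point so that $X=\gamma(\rd_t+v\rd_1)$ with $\gamma^{-2}=1-v^2$. Then
\[
T(\rd_t,X)=\gamma(e+v\,u_t\cdot\rd_1u)\ge\tfrac12\big(\gamma^{-1}|\rd_1u|^2+\gamma|\rd_2u|^2\big)\ge q .
\]
Hence $\cE_X(t)\ge\cN(t)\ge4\pi-C\eps(t)$. To finish, note that $\varrho\le2t$ and that $\iint t_1^2|u_t|^2t^{-3}\lesssim\eps(Nt_1)$.
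\end{proof}

\section{The structure of slowly varying solutions}\label{s:structure}

\subsection{Slow sequences}
We consider normalized solutions $u_n$ on $\{0<t\le M_n^{20}\}$, and we write
\[
\eps=\eps_n(1),\qquad\ell=\log(1/\eps),\qquad M=M_n .
\]

\begin{definition}\label{d:slow}
The sequence is \emph{slow} if $\eps\to0$ and one of the following holds uniformly for $M^{-20}\le t\le M^{20}$:
\begin{enumerate}[label=(\Roman*)]
\item $m_1(t)\le M$ and $\eps(t)=(1+o(1))\eps$;
\item $m_2(t)\le M$ and $\eps(t)\approx\eps$, and in addition $\eps\log^4M\to0$.
\end{enumerate}
\end{definition}

In both cases $\eps\gtrsim M^{-2}$, by \eqref{m-eps}. In this section and the next, implicit constants may depend on the constants in (II).

We call a sequence of functions $f(t)$ \emph{negligible} if the average of $|f|$ with respect to $dt/t$ is $o(\eps)$ on every sequence of intervals in $[M^{-1},M]$ whose logarithmic length tends to infinity. The main result of the section is the following.

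\begin{proposition}\label{p:structure}
For a slow sequence, the functions
\[
\int_{\sigma t<r<t}e\,dx\quad(\sigma\in(0,1)\text{ fixed})\qquad\text{and}\qquad\eps(t)-2\pi\ell\,b(t)^2
\]
are negligible.
\end{proposition}

Our starting point is that
\[
\mathcal D(t):=t\cE'(t)+t^{-2}\int_{B_t}|Su|^2
\]
is negligible. Indeed, on an interval of logarithmic length $\Lambda$, Lemma~\ref{l:mono} bounds its average by $C\eps(1/\log N+\sqrt N/\Lambda)$ for each fixed $N$.

We say that a sequence of times $t_n\in[M^{-1},M]$ is \emph{good} if
\begin{equation}\label{good}
\int_{t_n/N}^{Nt_n}\mathcal D\,\frac{dt}t=o(\eps)\qquad\text{for every fixed }N .
\end{equation}
By Chebyshev's inequality and a diagonal argument, good times can be chosen inside any sets that fill a fixed fraction of intervals as above. This gives the following criterion:
\begin{equation}\label{criterion}
\text{if $0\le f\lesssim\eps$ and }\int_{t_n}^{2t_n}f\,\frac{dt}t=o(\eps)\text{ along all good subsequences, then $f$ is negligible.}
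\end{equation}
In the next three subsections we fix a good sequence and rescale it to $t_n=1$. The bounds in Definition~\ref{d:slow} then hold for $M^{-19}\le t\le M^{19}$.

\subsection{The bulk of the cone}

\begin{lemma}\label{l:bulk}
We have $\eps^{-1/2}\rd u\to0$ in $L^2_{loc}(\{0<r<t\})$.
\end{lemma}

\begin{proof}
By \eqref{moments} and the Poincar\'e inequality, there are points $c_n\in\Sp^2$ such that $z_n=\eps^{-1/2}(u-c_n)$ and $\rd z_n$ are bounded in $L^\infty L^2$ on compact subsets of $\{0<r\le t\}$. Let $z$ be a weak limit. Then $\Box z=0$. By \eqref{good} we have $Sz=0$, and by \eqref{flux} and \eqref{good} the trace of $z$ on $\{r=t\}$ is constant. We subtract this constant.

A self-similar free wave is a harmonic function of $y=x/(t+\sqrt{t^2-r^2})$, which here ranges over the punctured unit disc. Since $z$ vanishes on the boundary, each of its angular Fourier modes is a multiple of $|y|^k-|y|^{-k}$, or of $\log|y|$ when $k=0$. These functions behave like $\sqrt{1-r/t}$ near $r=t$, so their radial derivatives are not square integrable there. But $\rd z$ is square integrable up to $\{r=t\}$. Hence $z=0$.

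The convergence is strong by Lemma~\ref{l:compact}, applied with $h_n=c_n$ and $Y=S$.
\end{proof}

\subsection{The boundary layer}

\begin{lemma}\label{l:layer}
We have $\int_1^2\int_{\sigma t<r<t}e\,dx\,dt=o(\eps)$ for each $\sigma\in(0,1)$.
\end{lemma}

The idea is that energy travelling along the boundary would have to occupy a very thin shell at the distant time $M^{10}$. This is prevented by the bound on $m_1$ or $m_2$. The argument in case (I) follows the use of Theorem~\ref{t:channel} in \cite{DJKM}.

\begin{proof}[Proof in case {\rm(I)}]
\step{Step 1: Choice of two times}
Choose $T\approx M^{10}$ with $\int_{B_T}|\rd u|^4\lesssim M^2T^{-2}$. By H\"older's inequality,
\begin{equation}\label{thin}
\int_{T-1<r<T}e(T)\lesssim MT^{-1/2}\lesssim M^{-4}=o(\eps).
\end{equation}

For $0<\kappa<\frac14$, the flux through $\{r=t-\kappa,\ \frac12\le t\le1\}$ is $O(\eps)$, by \eqref{basic} and \eqref{moments}. Integrating over these cones gives
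\[
\int_{1/2}^1\int_{t-\kappa<r<t}\big(|Lu|^2+|r^{-1}\rd_\theta u|^2\big)\lesssim\kappa\eps .
\]
Together with Lemma~\ref{l:bulk}, this provides $\kappa_n\to0$ and $t_*\in[\frac12,1]$ such that, at time $t_*$,
\begin{equation}\label{outgoing}
\int_{t_*/8<r<t_*-\kappa_n}e+\int_{t_*-\kappa_n<r<t_*}\big(|Lu|^2+|r^{-1}\rd_\theta u|^2\big)=o(\eps).
\end{equation}

\step{Step 2: Extension outside the cone}
In case (I) we have $\cF(\frac12,T)=o(\eps)$. Truncating $\tilde u_T$ on $\{T<r<2T\}$ and smoothing, we extend the data of $u$ from $B_T$ to classical data with energy $o(\eps)$ outside $B_T$. Let $\hat u$ be the solution with these data, for $t\le T$.

Inside the cone $\hat u=u$. Outside the cone its energy is at most $o(\eps)+\cF(t,T)$. So no energy concentrates, $\hat u$ is classical on $[\frac12,T]$, and its energy outside the cone is $o(\eps)$ on this interval.

\step{Step 3: The channel of energy}
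Truncate $\hat u$ at time $t_*$ on $\{t_*/8<r<t_*/4\}$, so as to remove the bubble. The resulting solution $\check u$ has energy $O(\eps)$. It equals $\hat u$ when $t_*\le t\le T$ and $r>t-t_*/2$.

Suppose that its energy is $\gtrsim\eps$ along a subsequence. By \eqref{outgoing} and Step~2, Theorem~\ref{t:channel} applies after rescaling by $t_*$. So $\hat u(T)$ has energy $\gtrsim\eps$ in $\{r>T-1\}$. This contradicts \eqref{thin} and Step~2.

Therefore $\int_{t_*/2<r<t_*}e(t_*)=o(\eps)$. The energy inequality then gives $\int_{t-t_*/2<r<t}e(t)=o(\eps)$ for $1\le t\le2$. Lemma~\ref{l:bulk} covers the remaining region.
\end{proof}

In case (II) the flux is comparable to $\eps$, so Theorem~\ref{t:channel} no longer applies. On the other hand, the solution is now almost linear away from the bubble.

\begin{proof}[Proof in case {\rm(II)}]
Choose times $1=t_0<t_1<\dots<t_K=T\approx M^{10}$ with $1.05\le t_{j+1}/t_j\le1.2$ and
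\[
\|\rd^2u(t_j)\|_{L^2(B_{t_j})}\lesssim M/t_j,\qquad j\ge1 .
\]
Let $\Omega_j=\{t_j\le t\le t_{j+1},\ t/2\le r\le t\}$ and $\mu=(\eps\log M)^{1/2}$.

\step{Step 1: Linear approximation in $\Omega_j$}
Rescale so that $t_{j+1}=1$. On the annulus $\{\frac14\le r\le1\}$ we have $\|\rd u(1)\|_{L^2}\lesssim\sqrt\eps$ and $\|\nb\rd u(1)\|_{L^2}\lesssim M$. Since $\eps\gtrsim M^{-2}$, summation over dyadic frequencies shows that compactly supported functions with these two bounds have $\dot B^1_{2,1}\times\dot B^0_{2,1}$ norm $O(\mu)$. In particular, $u(1)$ has oscillation $O(\mu)$ on the annulus.

Using a Sobolev extension operator in a chart of $\Sp^2$, we extend the data from the annulus to classical data with the same bounds. The region $\Omega_j$ lies in the domain of determinacy of the annulus. By Theorem~\ref{t:besov}, we can write $u=w_j+v_j$ in $\Omega_j$. Here $w_j$ is a free wave, $v_j$ has zero data at $t_{j+1}$, and $\|\rd v_j\|_{L^\infty L^2}\lesssim\mu^2$.

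\step{Step 2: Duhamel's formula}
Let $\chi$ be a smooth function of $r/t$ that vanishes for $r/t\le\frac12$ and equals $1$ for $r/t\ge\frac34$. Let $\bar u$ be the mean of $u$ over $\{1<t<2,\ \frac12<r/t<\frac34\}$, and put $U=\chi(u-\bar u)$. Then
\[
\Box U=\chi\Box u+f,\qquad f=[\Box,\chi](u-\bar u).
\]
We solve this equation in the cone, starting from time $T$. We estimate each contribution to $\|\rd U(t)\|_{L^2(B_t)}$ for $1\le t\le2$.

The data at time $T$ have an extension to $\R^2$ with $\|\rd U\|_{L^2}\lesssim1$ and $\|\nb\rd U\|_{L^2}\lesssim M/T$. The gradient of the corresponding free wave has $L^4$ norm $O((M/T)^{1/2})=o(\sqrt\eps)$.

In $\Omega_j$ we have $\chi\Box u=\Box(\chi v_j)-[\Box,\chi]v_j$. So this part of the source generates a wave with energy norm $O(\mu^2)$. The sum over $j$ is $O(\eps\log^2M)=o(\sqrt\eps)$.

It remains to consider the restriction $f_j$ of $f$ to $[t_j,t_{j+1}]$. By \eqref{moments} and the Poincar\'e inequality, $\|f_j\|_{L^1L^2}\lesssim(1+j)\sqrt\eps$. For fixed $j$ this norm is $o(\sqrt\eps)$, by Lemma~\ref{l:bulk}. For $t_j\ge32$, the support of $f_j$ lies in $\{r\le\frac34t\}$ and is uniformly timelike separated from $\{r\le t\le2\}$. The gradient of the fundamental solution is $O(t_j^{-2})$ there. So the contribution of $f_j$ is $O(t_j^{-1}(1+j)\sqrt\eps)$. By dominated convergence, the sum over $j$ is $o(\sqrt\eps)$.

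Thus $\|\rd u(t)\|_{L^2(3t/4<r<t)}=o(\sqrt\eps)$ for $1\le t\le2$. Lemma~\ref{l:bulk} completes the proof.
\end{proof}

\subsection{The neck and the bubble}
The neck contains an unbounded number of scales. We therefore need an estimate that can be summed over them. Let $w(\sigma)=\min(\sigma,\sigma^{-1})$.

\begin{lemma}\label{l:local}
For each $\eta>0$ there is $K$ with the following property. Let $u$ be normalized with $\eps(4)\le K^{-1}$. Let $t_0\in[\frac34,3]$ and $\rho_0:=\rho(t_0,x_0)\le K^{-1}$. Let $\mathcal B$ be the space-time ball of radius $\rho_0/10$ around $(t_0,x_0)$. Then
\begin{equation}\label{local}
\int_{\mathcal B}|\psi|^2\le\int_{|t-t_0|<\rho_0}\int_{B_t}w\Big(\frac\rho{\rho_0}\Big)\Big(\eta(|\psi|^2+|u_t|^2)+K|Su|^2\Big)\,dx\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\eta$, and suppose that \eqref{local} fails along a sequence with $K\to\infty$.

\step{Step 1: Rescaling}
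Translate $(t_0,\xi(t_0))$ to the origin, and rescale by $\rho_0$. Put $\delta^2=\int_{\mathcal B}|\psi|^2$ in the new variables. Then $\delta\to0$, by \eqref{basic}. By Lemma~\ref{l:slow}, $\rho\to\lambda_\infty+|x|$ uniformly for $|t|<1$, where $\lambda_\infty\in[0,1]$.

If $\lambda_\infty>0$, let $\Omega=\R^2$. In this case $u$ converges in $L^2_{loc}$ to a ground state $Q$, by \eqref{basic} and \eqref{mod1}. If $\lambda_\infty=0$, let $\Omega=\R^2\setminus\{0\}$. In this case $u$ converges to a constant, which we also call $Q$. In both cases $\mathcal B$ stays in a compact subset of $(-\frac12,\frac12)\times\Omega$. Also, the energy of $u(t)$ is uniformly small on sufficiently small discs in $\Omega$.

The field $t^{-1}S$ becomes $\rd_t+V\cdot\nb$, where
\[
V=\frac{\xi(t_0)+\rho_0x}{t_0+\rho_0t}\longrightarrow0\qquad\text{locally uniformly.}
\]
The failure of \eqref{local} gives
\begin{equation}\label{fail}
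\int_{-1}^1\!\int w(\rho)(|\psi|^2+|u_t|^2)\le\delta^2/\eta,\qquad
\int_{-1}^1\!\int w(\rho)|u_t+V\cdot\nb u|^2=o(\delta^2).
\end{equation}

\step{Step 2: Strong convergence}
We work on a small disc $B\Subset\Omega$, which we shrink as needed, and on the interval $|t|\le\frac12$. By \eqref{excess-current} and \eqref{fail}, both $\psi$ and $u_t$ are $O(\delta)$ in $L^\infty L^2(B)$. Let $h^t$ be the harmonic replacement of $u(t)$ on $B$, and put $h=h^0$.

By \eqref{replace}, $\|u(t)-h^t\|_{H^1}\lesssim\delta$. Hence $\|h^t-h\|_{L^2}\lesssim\delta$. Harmonic maps of small energy satisfy uniform interior bounds. So $|\Delta(h^t-h)|\lesssim|h^t-h|+|\nb(h^t-h)|$ on a smaller disc, and Caccioppoli's inequality gives $\|h^t-h\|_{H^1}\lesssim\delta$. Therefore $z=(u-h)/\delta$ and $\rd z$ are bounded in $L^\infty L^2$.

Let $V_0=V|_{t=0}$. By \eqref{fail},
\[
z_t=-\delta^{-1}V_0\cdot\nb h+o(1)\qquad\text{in }L^2 .
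\]
Since $V_0$ is a conformal Killing field, $V_0\cdot\nb h$ solves the linearized harmonic map equation. By interior elliptic estimates, $z_t$ is precompact and its limits do not depend on $t$. Lemma~\ref{l:compact} now shows that $\rd z$ is precompact.

Next, $\psi[h]/\delta$ is bounded in $L^2$ by \eqref{replace}, and it solves the elliptic equation $(D_1-JD_2)\psi[h]=0$. So it is precompact as well. Finally,
\[
\psi[u]/\delta=\psi[h]/\delta+\rd_1z+u\times\rd_2z+z\times\rd_2h .
\]
We conclude that $\psi/\delta\to\Psi$ and $u_t/\delta\to\Phi$ strongly in $L^2_{loc}((-\frac12,\frac12)\times\Omega)$. The limit $\Phi$ is independent of $t$. The limit $\Psi$ is tangent to $\Sp^2$ at $Q$, and it is not zero.

\step{Step 3: A Liouville theorem}
Divide \eqref{noether} by $\delta$ and pass to the limit. For almost every $t$ we obtain
\begin{equation}\label{limit}
\rd_1(Q\times\Psi)+\rd_2\Psi=0\quad\text{in }\Omega,\qquad\int w(\lambda_\infty+|x|)|\Psi|^2\,dx<\infty .
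\end{equation}
The tangential part of this equation is $(D_1-JD_2)\Psi=0$. We identify $J$ with $i$, and we write $\zeta=x_1+ix_2$.

Suppose first that $\lambda_\infty>0$. The section $\rd_1Q$ does not vanish, and it satisfies $(D_1+JD_2)\rd_1Q=0$. If we write $\Psi=f\,\rd_1Q/|\rd_1Q|^2$, then the equation says that $f$ is an entire function of $\bar\zeta$. We have $|f|\lesssim|\Psi|$, so $\int|f|^2(1+|x|)^{-1}dx<\infty$. Thus $f=0$.

Suppose next that $\lambda_\infty=0$. Then $\Psi$ has a Laurent expansion in $\bar\zeta$, and the integrability in \eqref{limit} leaves only $\Psi=c(t)/\bar\zeta$. To find $c$, we test \eqref{noether} with $\chi(t)\varphi(r)$, where $\varphi$ is a cutoff equal to $1$ near the origin. By \eqref{fail},
\[
\delta^{-1}\int_{-1}^1\int_{r<\sigma}|u_t|\lesssim_\eta\sigma^{1/2}\qquad\text{for small }\sigma .
\]
So the term with the time derivative converges to $\iint\chi'\varphi\,Q\times\Phi=0$. What remains is
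\[
0=\iint\chi\,(\rd_1\varphi-i\rd_2\varphi)\Psi=-2\pi\int\chi(t)c(t)\,dt .
\]
Hence $c=0$. In both cases $\Psi=0$, which is a contradiction.
\end{proof}

\begin{corollary}\label{c:psi}
Along a good sequence, $\int_1^2\int_{B_t}|\psi|^2=o(\eps)$.
\end{corollary}

\begin{proof}
Integrate \eqref{local} with respect to $\rho_0^{-3}dx_0\,dt_0$. By Lemma~\ref{l:slow}, the left-hand side controls the integral of $|\psi|^2$ over $\{1\le t\le2,\ \rho\le(2K)^{-1}\}$.

On the right, for fixed $t_0$, the measure $dx_0$ pushes forward to at most $2\pi\rho_0\,d\rho_0$. We integrate first in $t_0$, and then use $\int_0^\infty w(\rho/\rho_0)\,d\rho_0/\rho_0=2$. This gives
\[
\int_1^2\int_{\rho\le(2K)^{-1}}|\psi|^2\lesssim\eta\eps+K\int_{1/2}^4\int_{B_t}|Su|^2=\eta\eps+o(\eps).
\]
The rest of $B_t$ contributes $o(\eps)$, by Lemma~\ref{l:layer} and \eqref{mod2}. Since $\eta$ is arbitrary, the claim follows.
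\end{proof}

\subsection{Proof of Proposition~\ref{p:structure}}
By \eqref{criterion}, Lemma~\ref{l:layer} and Corollary~\ref{c:psi}, the functions $\int_{\sigma t<r<t}e$ and $\int_{B_t}|\psi|^2$ are negligible. We now examine the identity
\[
\eps(t)=(\cN(t)-4\pi)+\frac12\int_{B_t}|\psi|^2+\frac12\int_{B_t}|u_t|^2 .
\]

On $\rd B_t$ we have $\int|\rd_\theta u|^2d\theta\le2t\cE'(t)$. When this is small, the boundary loop can be filled by a disc of area $O(t\cE')$. So in all cases $\cN(t)$ is within $O(t\cE')$ of $4\pi\mathbb Z$. By \eqref{basic}, $|\cN-4\pi|\lesssim\mathcal D$, which is negligible.

For the kinetic term, write
\[
u_t=t^{-1}Su-t^{-1}x\cdot\nb(u-Q_t)-t^{-1}x\cdot\nb Q_t .
\]
The squared $L^2$ norm of the first term is negligible. That of the second is bounded by a constant times
\[
\sigma^2\eps+\int_{\sigma t<r<t}e+\sigma^{-2}b^2
\]
for each fixed $\sigma$. Since $b^2\lesssim\eps/\ell$, it is negligible too. For the third, \eqref{gs} and \eqref{mod2} give
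\[
t^{-2}\int_{B_t}|x\cdot\nb Q_t|^2=8\pi b^2\log\frac1b+o(\eps).
\]
Finally, $b^2\big|2\log\frac1b-\ell\big|=b^2|\log(b^2/\eps)|=o(\eps)$, because $b^2/\eps\to0$. Thus $\frac12\int|u_t|^2-2\pi\ell b^2$ is negligible. \qed

\section{Radiation through the cone}\label{s:rad}

In this section we return to the time normalization of Definition~\ref{d:slow}.

\begin{proposition}\label{p:rad}
Fix $0<a\le\frac1{10}$, and let $\tau=\eps^a$. For a slow sequence,
\begin{equation}\label{rad}
\cF(\tau,1)\ge4\pi\int_\tau^1b(t)^2\,\frac{dt}t-o(\eps).
\end{equation}
Consequently,
\begin{equation}\label{drop}
\eps(1)\ge(1+2a-o(1))\,\eps(\tau).
\end{equation}
\end{proposition}

\subsection{The bubble as a dipole}
Let $\alpha_1(t),\alpha_2(t)\in\R^3$ be the first two columns of $\lambda(t)R(t)$. Then $\alpha=(\alpha_1,\alpha_2)$ satisfies $|\alpha|^2=2\lambda^2$. From \eqref{gs} and $\Delta Q=-|\nb Q|^2Q$ we compute
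\begin{equation}\label{dipole-moment}
\int_{\R^2}\Delta Q_t=0,\qquad\int_{\R^2}x_j\Delta Q_t=-4\pi\alpha_j .
\end{equation}

\begin{lemma}\label{l:dipole}
Let $t\le1$, and let $\varphi:\R^2\to\R^3$ satisfy $\varphi(0)=0$. Then
\[
\int_{B_t}\Box u\cdot\varphi=-4\pi\sum_j\alpha_j\cdot\rd_j\varphi(0)+O(\eps\|\varphi\|_{C^2}).
\]
\end{lemma}

\begin{proof}
With $Q=Q_t$ and $z=u-Q$, equation \eqref{wm} gives
\[
|\Box u-\Delta Q|\lesssim|z||\nb Q|^2+|\nb z||\nb Q|+|\nb z|^2+|u_t|^2 .
\]
So $\int_{B_t}r|\Box u-\Delta Q|\lesssim t\eps$, by \eqref{basic} and \eqref{mod1}. In $\int_{B_t}\Delta Q\cdot\varphi$ we replace $\varphi$ by its linear part. The error is $O(\|\varphi\|_{C^2}\int_{B_t}r^2|\nb Q|^2)$, which is acceptable by \eqref{mod1}. We then extend the integral to $\R^2$, with error $O(\|\varphi\|_{C^1}\lambda^2/t)$, and apply \eqref{dipole-moment}.
\end{proof}

\begin{lemma}\label{l:smooth}
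There is a smooth function $\beta=(\beta_1,\beta_2)$ on $[2\tau,\frac12]$ with
\[
|\beta-\alpha|\lesssim\tau^2\sqrt\eps,\qquad|\beta'|\lesssim\sqrt\eps,\qquad|\beta''|\lesssim\tau^{-2}\sqrt\eps .
\]
\end{lemma}

\begin{proof}
Let $\varphi_j$ be $x_j$ times a standard cutoff to $\{r\lesssim\tau^2\}$. For $t\ge\tau$, put $\tilde\beta_j=-\frac1{4\pi}\int u\,\Delta\varphi_j$. Then $|\tilde\beta'|\lesssim\|u_t\|_{L^2}\lesssim\sqrt\eps$. Note that $\lambda+|\xi|\lesssim\sqrt\eps\le\tau^4$. By \eqref{mod1} and \eqref{dipole-moment},
\[
|\tilde\beta-\alpha|\lesssim\tau^2\sqrt\eps+\lambda^2\tau^{-2}\lesssim\tau^2\sqrt\eps .
\]
It remains to mollify $\tilde\beta$ in time at scale $\tau^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:rad}}

\step{Step 1: The test wave}
Let $\chi$ be a cutoff supported in $[2\tau,1/(2\ell)]$ and equal to $1$ on $[4\tau,1/(4\ell)]$, with $0\le\chi\le1$ and $|\chi^{(k)}|\lesssim t^{-k}$. Set
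\[
\mathcal Y=\int\chi^2\frac{|\beta|^2}{t^3}\,dt .
\]
By \eqref{mod2} and Lemma~\ref{l:smooth}, $b^2+|\beta|^2/t^2\lesssim\eps/\ell$. The part of $[\tau,1]$ where $\chi\ne1$ has logarithmic length $O(\log\ell)$. Therefore
\begin{equation}\label{Y}
\mathcal Y=2\int_\tau^1b^2\,\frac{dt}t+o(\eps)=O(\eps).
\end{equation}

Let $G=(G_1,G_2)$ be the even, compactly supported function on $\R$ with $G'=-\chi^2\beta/t^2$ for $t>0$. Define the free wave
\[
W(t,x)=\frac1\pi\int_{\Sp^1}\sum_j\omega_j\,G_j(t+x\cdot\omega)\,d\omega .
\]
On the time axis,
\[
W_t(t,0)=0,\qquad\rd_jW_t(t,0)=G_j''(t).
\]
The function $G$ is constant on $[-2\tau,2\tau]$ and on $[1/(2\ell),\infty)$. So $W$ vanishes where $|t|+r\le2\tau$ and where $t-r\ge1/(2\ell)$. By Lemma~\ref{l:smooth},
\begin{equation}\label{G-bounds}
|G''|\lesssim t^{-2}\sqrt\eps,\qquad\|W_t(t)\|_{C^2}\lesssim\tau^{-4}\sqrt\eps .
\end{equation}

By Plancherel's theorem in polar coordinates, a superposition $\int_{\Sp^1}f(t+x\cdot\omega,\omega)\,d\omega$ has squared energy norm $4\pi\int_{\Sp^1}\|f(\cdot,\omega)\|_{\dot H^{1/2}}^2\,d\omega$. Here $\|f\|_{\dot H^{1/2}}^2$ is normalized to be the Dirichlet integral of the harmonic extension to the half-plane. Thus $\|\rd W\|_{L^2}^2=4\|G\|_{\dot H^{1/2}}^2$. Since $G$ is even, we can compare its harmonic extension with its radial extension. This gives
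\begin{equation}\label{W-energy}
\|\rd W\|_{L^2}^2\le4\pi\int_0^\infty t|G'|^2\,dt\le4\pi\mathcal Y .
\end{equation}

\step{Step 2: The pairing}
By Proposition~\ref{p:structure}, there is $t_0\in[1/\ell,1]$ with $\int_{t_0/2<r<t_0}e(t_0)=o(\eps)$. Put
\[
\Pi(t)=\int_{B_t}(u_t\cdot W_t+\nb u\cdot\nb W).
\]
The support properties of $W$ give $\Pi(\tau)=0$ and $\Pi(t_0)=o(\eps)$. Let $g_W(x)=W(|x|,x)$. The polarized energy identity reads
\[
\Pi(t_0)-\Pi(\tau)=\int_{\tau<r<t_0}\nb g\cdot\nb g_W-\int_\tau^{t_0}\int_{B_t}\Box u\cdot W_t .
\]
The flux of $W$ through the cone is at most its energy, so $\|\nb g_W\|_{L^2}\le\|\rd W\|_{L^2}$. We apply Lemma~\ref{l:dipole} with $\varphi=W_t$. By \eqref{G-bounds}, the error is $O(\eps^{3/2}\tau^{-4})=o(\eps)$. Using \eqref{flux} and \eqref{W-energy}, we obtain
\begin{equation}\label{pairing}
4\pi\int_0^\infty\alpha\cdot G''\,dt\le\sqrt{2\cF(\tau,1)}\,\sqrt{4\pi\mathcal Y}+o(\eps)\le\cF(\tau,1)+2\pi\mathcal Y+o(\eps).
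\end{equation}

\step{Step 3: Conclusion}
Replacing $\alpha$ by $\beta$ on the left of \eqref{pairing} costs $O(\tau\eps)$. Two integrations by parts give
\[
\int_0^\infty\beta\cdot G''\,dt=\int\chi^2\frac{\beta\cdot\beta'}{t^2}\,dt=\mathcal Y-\int\chi\chi'\frac{|\beta|^2}{t^2}\,dt=\mathcal Y+O(\eps/\ell).
\]
So $\cF(\tau,1)\ge2\pi\mathcal Y-o(\eps)$. By \eqref{Y}, this is \eqref{rad}.

The interval $[\tau,1]$ lies in $[M^{-1},M]$ and has logarithmic length $a\ell$. Hence Proposition~\ref{p:structure} turns \eqref{rad} into
\[
\eps(1)-\eps(\tau)\ge\frac2\ell\int_\tau^1\eps(t)\,\frac{dt}t-o(\eps)\ge2a\,\eps(\tau)-o(\eps).
\]
Since $\eps(\tau)\approx\eps$, this proves \eqref{drop}. \qed

\section{Proofs of the main results}\label{s:proofs}

\subsection{The Decay Theorem}
Estimate \eqref{drop} is incompatible with case (I) of Definition~\ref{d:slow}. So there are no slow sequences of type (I). By scaling and \eqref{m-eps}, this means the following.

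\begin{lemma}\label{l:step}
There are $\eps_0,\delta_0>0$ with the following property. If $u$ is normalized and $m_1\le M$ on $[M^{-40}t,t]$, where $M\ge1$, then
\[
\eps(M^{-40}t)\le(1-\delta_0)\,\eps(t).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:decay}]
\step{Proof of (1)}
By \eqref{m-eps} we have $M_1(t)\ge2$. Starting from time $1$, we can apply Lemma~\ref{l:step} with $M=M_1(t)$ a total of $\lfloor|\log t|/(40\log M)\rfloor$ times.

\step{Proof of (2)}
The bound for $\lambda$ is contained in \eqref{mod2}. Put $s_*=|\log t_n|$. Fix $A$ such that $M_2(t_n)\le M:=e^{A\sqrt{s_*}}$, and let $y(s)=-\log\eps(e^{-s})$. This function is continuous and nondecreasing. By part (1) and \eqref{m-eps},
\begin{equation}\label{y}
\frac{cs}{A\sqrt{s_*}}-C\le y(s)\le2A\sqrt{s_*}+C,\qquad0\le s\le s_* .
\end{equation}

Fix small $a,\sigma>0$ and a large number $B$. Call a point $s\in[\sigma s_*,(1-\sigma)s_*]$ \emph{regular} if
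\[
y(s+20\log M)-y(s-20\log M)\le B .
\]
The integral of the left-hand side in $s$ is at most $40\,y(s_*)\log M$. So the points that are not regular have measure $O(A^2s_*/B)$.

Take any sequence of regular points $s$, and rescale $e^{-s}$ to $1$. The lower bound in \eqref{y} gives $\eps\log^4M\to0$, so we obtain a slow sequence of type (II). By \eqref{drop},
\[
y(s+ay(s))-y(s)\ge\log(1+2a)-o(1),
\]
uniformly over regular $s$. Thus, across the interval $[s,s+ay(s)]$, the function $y^2$ increases by at least $\frac2a(\log(1+2a)-o(1))$ times the length of the interval.

The regular set is closed. Proceeding from left to right, we cover it by intervals of this form with disjoint interiors. They lie in $[0,s_*]$, by \eqref{y}. Summing over them gives
\[
\liminf_{n\to\infty}\frac{y(s_*)^2}{s_*}\ge\frac{2\log(1+2a)}a\Big(1-2\sigma-\frac{CA^2}B\Big).
\]
Now let $B\to\infty$ and $a,\sigma\to0$. The right-hand side tends to $4$, as required.
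\end{proof}

\subsection{The Rate Theorem}

\begin{lemma}\label{l:normalize}
Let $u$ be as in Theorem~\ref{t:rate}. After a translation, a time reversal, a Lorentz boost with speed $O(\sqrt{\eps_0})$, a dilation, and possibly a reflection of $\Sp^2$, its restriction to $C$ is normalized.
\end{lemma}

\begin{proof}
Move the point $(T,x_0)$ of Theorem~\ref{t:ST} to the origin, and reverse time. The bubble has energy $4\pi|d|(1-|v|^2)^{-1/2}$, where $v$ is its velocity. So $d=\pm1$ and $|v|\lesssim\sqrt{\eps_0}$. The rest of the solution has energy at most $\eps_0$. Since $|p|,|q|\le e$, it follows that $|\cP(0+)|\lesssim\sqrt{\eps_0}$ and $|\cN(0+)-4\pi d|\le\eps_0$. We know that $\cN(0+)\in4\pi\mathbb Z$. Hence $\cN(0+)=4\pi$, after a reflection of the target if necessary.

The quantities $\cE$, $\cP$ and $\cN$ are integrals of conserved currents over sections of the cone. Changing the section changes them by at most a multiple of the flux between the two sections, and this flux tends to zero at the vertex. So $(\cE,\cP)(0+)$ transforms as a Lorentz vector, while $\cN(0+)$ is invariant.

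A boost now gives $\cP(0+)=0$ without increasing $\cE(0+)$. A dilation then gives $\cE(1)\le4\pi+\eps_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rate}]
Let $H_2(t)$ and $H_1(t)$ be the left-hand sides of \eqref{rate-H2} and \eqref{rate-Lip}. In the original coordinates,
\[
\|\rd u\|_{L^4}^4\lesssim\min\big(\|\rd u\|_{L^\infty}^2,\|\nb\rd u\|_{L^2}^2\big),\qquad|u_{tt}|\lesssim|\nb^2u|+|\rd u|^2 .
\]
Inside the cone, the time variable of the normalized solution is comparable to the original $T-t$. So there is $c_1>0$, depending on $u$, such that
\[
M_i(t)\lesssim H_i(T-c_1t),\qquad i=1,2 .
\]

By \eqref{m-eps} and Theorem~\ref{t:decay}(1),
\[
2\log M_1(t)+C\ge\log\frac1{\eps(t)}\ge\frac{c|\log t|}{\log M_1(t)}-C .
\]
Thus $\log M_1(t)\gtrsim\sqrt{|\log t|}$ for small $t$, which proves \eqref{rate-Lip}.

For \eqref{rate-H2} it is enough to consider sequences $t_n\to0$ with $\log M_2(t_n)\le\sqrt{|\log t_n|}$. For these, \eqref{m-eps} and Theorem~\ref{t:decay}(2) give
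\[
M_2(t_n)\gtrsim\eps(t_n)^{-1/2}\ge\exp\Big((1-o(1))\sqrt{|\log t_n|}\Big).\qedhere
\]
\end{proof}

\subsection{The no-neck property}

\begin{proof}[Proof of Corollary~\ref{c:neck}]
The hypothesis gives $m_1(t)=O(t^{-\nu})$ and $\lambda(t)\gtrsim t^{1+\nu}$. Choose $\nu$ so small that $80\nu<1$ and $(1+80\nu)^3(1-\delta_0)\le1$. For small $t$, Lemma~\ref{l:step} applies with $M=t^{-2\nu}$. It gives $\eps(t^{1+80\nu})\le(1-\delta_0)\eps(t)$. By iteration, $\eps(t)=O(|\log t|^{-3})$.

Let $z=u(t)-Q_t$. By \eqref{mod1}, its mean over $\{|x-\xi|<\lambda\}$ is $O(\sqrt{\eps(t)})$. For $x\in B_t$, consider the means of $z$ over the intersections of $B_t$ with discs centered at $x$. Each doubling of the radius changes the mean by $O(\sqrt{\eps(t)})$. At radius $t^3$ the mean is within $O(t)$ of $z(x)$, since $|\nb z|=O(t^{-1-\nu})$. Hence
\[
\|z\|_{L^\infty(B_t)}=O\big(|\log t|\sqrt{\eps(t)}+t\big)\longrightarrow0 .
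\]

By \eqref{flux}, the mean of $u(t)$ over $\rd B_t$ varies by $O(\sqrt{\eps(2^{-j})})=O(j^{-3/2})$ on $[2^{-j-1},2^{-j}]$. So this mean converges as $t\to0$. Finally, $|u-Q_t(\infty)|\le|z|+O(b)$ on $\rd B_t$. Thus $Q_t(\infty)$ has the same limit.
\end{proof}

\end{document}
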